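\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem*{thm*}{Main Theorem}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title{\textbf{On the boundedness of holonomic modules over a quantum torus}}
\author{Claude}
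\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a parameter $q$ that is not a root of unity. We prove that holonomic systems of $q$-difference equations in $n$ variables with bounded multiplicity form a bounded family, for every $n$ and in every characteristic. It follows that an integrable rational $q$-difference system is gauge equivalent to one whose degree is bounded in terms of $n$, its rank and its degree growth.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ and an element $q\in k^\times$ that is not a root of unity. Let $A$ be the $k$-algebra with invertible generators $x_1,\dots,x_n,T_1,\dots,T_n$, where $T_ix_i=qx_iT_i$ and all other pairs of generators commute. This algebra is called the quantum torus. Finitely generated $A$-modules are the algebraic form of linear systems of $q$-difference equations in $n$ variables.

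Let $B_j\subset A$ be the span of the words of length at most $j$ in the generators and their inverses. Let $M$ be an $A$-module generated by a finite dimensional subspace $W$. The multiplicity
\[ e(M)=n!\cdot\limsup_{j\to\infty}\frac{\dim B_jW}{j^n} \]
does not depend on $W$, and $M$ is called holonomic if $e(M)$ is finite. The basic theory of holonomic modules is due to Sabbah \cite{sabbah}.

The multiplicity records only the leading term of the growth of $M$. In commutative geometry such an invariant does not control the size of a presentation. For instance, the torsion-free sheaves of rank one on a fixed surface are not bounded. For differential equations the situation is better. Esnault and Langer asked whether flat connections of bounded rank and irregularity form a bounded family. Mochizuki \cite{mochizuki} recently proved that they do, and deduced the boundedness of holonomic $\mathcal{D}$-modules with dominated characteristic cycle. In this paper we settle the corresponding problem for $q$-difference equations.

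\begin{thm*}[=Theorem \ref{thm: main}]
For all positive integers $n$ and $e$ there is a constant $C=C(n,e)$, independent of $k$ and $q$, with the following property. Every holonomic $A$-module of multiplicity at most $e$ is the cokernel of a matrix with at most $C$ rows and columns and with entries in $B_C$.
\end{thm*}

As a consequence, these modules are exactly the fibers of a flat family over a scheme of finite type (Corollary \ref{coroll: family}). We also obtain a statement about classical systems. Suppose that a system of rank $r$ over $k(x_1,\dots,x_n)$ has the property that the matrices of $T_i^{\pm j}$ have degree at most $\delta j+o(j)$. Theorem \ref{thm: rational} says that in a suitable basis the matrices of the $T_i$ have degree bounded in terms of $n$, $r$ and $\delta$.

When $n=1$, boundedness and moduli of difference equations are treated in the work of Rains on noncommutative surfaces \cite{rains}. We do not know of an earlier boundedness theorem for $q$-difference modules of arbitrary rank when $n\geq2$. For connections on surfaces, Hu and Teyssier \cite{hu-teyssier} bounded the de Rham cohomology before the appearance of \cite{mochizuki}. Mochizuki's proof uses the resolution of turning points and wild harmonic bundles, and it estimates the second Chern class of the Deligne--Malgrange lattice. Our argument is algebraic and does not use these results. Further motivation comes from Kontsevich \cite{kontsevich}, who proposes to compare constructible families of holonomic modules with families of Lagrangian cycles, and who discusses quantum tori in \S6 of that paper.

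In the first part of the paper (Section \ref{section: lattices}) we extend $M$ to a sheaf on a quantum toric variety. We show that the fan can be chosen to depend only on $n$ and $e$, and that every extension behaves like a logarithmic connection: it has residues along the boundary divisors. We then normalize the residues, in analogy with Deligne's canonical extension \cite{deligne}. The Lagrangian cones that occur here are those of the geometric invariant of Bieri--Strebel and Brookes--Groves \cite{bieri-strebel, brookes-groves}, and our use of them is modeled on Tevelev's tropical compactifications \cite{tevelev}. We give direct proofs of the facts that we need.

The second part (Sections \ref{section: fuchs} and \ref{section: boundedness}) bounds the normalized extension. Its main ingredient is Proposition \ref{prop: fuchs}, a Fuchs relation in any dimension that may be useful elsewhere. It expresses the whole Hilbert polynomial in terms of the boundary and the residues. It takes the place of the residue formula for the Chern classes of a logarithmic connection \cite[Appendix B]{esnault-viehweg}, and involves the Todd operators of Khovanskii and Pukhlikov \cite{khovanskii-pukhlikov}. We prove it by computing commutators on determinant lines, a device that was used for reciprocity laws in \cite{adk}. We then use the residues to control all invariant subsheaves, and through them the most positive part of the extension. For connections on curves this technique appears in \cite[Lemma 3.3]{simpson} and \cite{fernandez-herrero}. The last step follows Mumford's regularity argument \cite[Lecture 14]{mumford}.

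\section{Preliminaries}

\subsection{Notation}

Let $\Lambda=\ZZ^{2n}$, with its standard unimodular alternating form $\omega$, and let $|m|$ denote the $\ell^1$-norm. Fix a square root of $q$. The algebra $A$ has a basis of monomials $z^m$, $m\in\Lambda$, with
\[ z^mz^{m'}=q^{\omega(m,m')/2}z^{m+m'}. \]
The standard basis vectors of $\Lambda$ correspond to the $T_i$ and the $x_i$, and $B_j$ is spanned by the $z^m$ with $|m|\le j$. All modules are left modules.

Since $q$ has infinite order, there is a group homomorphism $\nu:k^\times\to\QQ$ with $\nu(q)=1$. We fix one. It vanishes on roots of unity.

A skew polynomial ring is one whose variables commute up to nonzero scalars. In such a ring a product of monomials is a nonzero multiple of a monomial. Therefore the Noetherian property, the division algorithm and the existence of a finite universal Gr\"obner basis for a graded submodule of a free module are proved as in the commutative case \cite[Ch.~1]{sturmfels}. In particular, twisted algebras of finitely generated commutative monoids are Noetherian.

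\subsection{Sheaves on a quantum toric variety}

The construction below is standard; see for example \cite{cls}. By a fan we mean the fan of a smooth projective toric variety, placed in $\Lambda_\RR$. Let $\Sigma$ be a fan. Write $G$ for the set of primitive generators of its rays, and $G(\sigma)=G\cap\sigma$ for $\sigma\in\Sigma$. Dual cones $\sigma^\vee$ and orthogonals $\sigma^\perp$ are taken with respect to $\omega$, so that
\[ \sigma^\vee=\{m\in\Lambda_\RR : \omega(g,m)\ge0\text{ for all }g\in G(\sigma)\}. \]
A subset $I\subset G$ is \emph{isotropic} if $I=G(\sigma_I)$ for a cone $\sigma_I\in\Sigma$ on which $\omega$ vanishes. We then call $\sigma_I$ isotropic as well.

Let $A_\sigma$ be the span of the $z^m$ with $m\in\sigma^\vee$. For $g\in G(\sigma)$ choose a monomial $t_g=z^m$ such that $\omega(g,m)=1$ and $\omega(h,m)=0$ for the other $h\in G(\sigma)$. It is a normal element of $A_\sigma$. The algebra of a face of $\sigma$ is obtained by inverting some of the $t_g$. Let $\fm_\sigma$ be the ideal generated by all of them.

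A \emph{coherent sheaf} $\cF$ consists of finitely generated $A_\sigma$-modules $\cF(\sigma)$, together with compatible isomorphisms $A_\tau\otimes_{A_\sigma}\cF(\sigma)\cong\cF(\tau)$ for the faces $\tau\subset\sigma$. Its cohomology is computed by the \v{C}ech complex of the maximal cones.

Write elements of $\ZZ^G$ as $a=\sum a_gD_g$. Let $\cO(a)(\sigma)$ be the span of the $z^m$ with $\omega(g,m)\ge-a_g$ for all $g\in G(\sigma)$. This is an invertible $A_\sigma$-bimodule, and we set $\cF(a)=\cO(a)\otimes\cF$. There are natural morphisms $\cF(a)\to\cF(a')$ for $a\le a'$. For $m\in\Lambda$ put $\ell(m)=\sum_g\omega(m,g)D_g$. Left multiplication gives an isomorphism of sheaves of $k$-vector spaces
\begin{equation}\label{eqn: shift}
z^m:\cF(a)\xrightarrow{\ \sim\ }\cF(a+\ell(m))
\end{equation}
that commutes with the natural morphisms.

For $J\subset G$, let $\cF_J$ be the cokernel of $\bigoplus_{g\in J}\cF(-D_g)\to\cF$. Thus $\cF_J(\sigma)=\cF(\sigma)/\sum_{g\in J}t_g\cF(\sigma)$ if $J\subset G(\sigma)$, and $\cF_J(\sigma)=0$ otherwise. We abbreviate $\cF_{\{g\}}$ to $\cF_g$.

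\begin{lemma}\label{lemma: artin-rees}
Let $\fa\subset A_\sigma$ be the ideal generated by some of the $t_g$. Let $N'\subset N$ be finitely generated $A_\sigma$-modules.
\begin{enumerate}[(i)]
\item $N'\cap\fa^jN\subset\fa N'$ for $j\gg0$.
\item If $N=\fa N$, then $N'=\fa N'$.
\item If $t_g$ acts surjectively on $N$, then it acts bijectively.
\end{enumerate}
\end{lemma}
\begin{proof}
The Rees algebra $\bigoplus\fa^j$ is a twisted algebra of a finitely generated monoid, so it is Noetherian. Hence the usual proof of the Artin--Rees lemma gives (i). Part (ii) follows from (i). For (iii), apply (ii) to the kernel of $t_g$, which is a submodule because $t_g$ is normal.
\end{proof}

\subsection{Cohomology}

Choose a lattice polytope $P=\{m:\ell(m)\le d\}$ with normal fan $\Sigma$, where $d\in\ZZ^G$. After dilating and translating, we may assume the following: $P$ contains all $m$ with $|m|\le1$, every face of $P$ has a lattice point in its relative interior, and every lattice point of $jP$ is a sum of $j$ lattice points of $P$. Set $\cF\tw{j}=\cF(jd)$.

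Let $S$ be the graded skew polynomial ring with variables $y_m$, $m\in P\cap\Lambda$, and relations $y_my_{m'}=q^{\omega(m,m')}y_{m'}y_m$. Let $N_P$ be the number of variables. The variable $y_m$ acts on $\bigoplus_j\cF\tw{j}$ by (\ref{eqn: shift}) followed by the natural morphism. The next lemma is a case of the noncommutative Serre theorems \cite{artin-zhang}. We include the short proof.

\begin{lemma}\label{lemma: serre}
Let $\cF$ be a coherent sheaf.
\begin{enumerate}[(i)]
\item The spaces $H^i(\cF)$ and $\operatorname{End}(\cF)$ are finite dimensional, and $H^i(\cF\tw{j})=0$ for $i>0$ and $j\gg0$.
\item Suppose that $H^i(\cF\tw{j})=0$ for all $i>0$ and $j\ge j_0$. Then the $S$-module $\bigoplus_{j\ge j_0}H^0(\cF\tw{j})$ has generators and relations in degrees less than $j_0+N_P$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\sigma,\tau$ be maximal cones, with corresponding vertices $u,u'$ of $P$. Then $A_{\sigma\cap\tau}$ is the localization of $A_\tau$ at $z^{u-u'}$. As in \cite[II.5.14]{hartshorne}, every element of $\cF(\sigma)$ therefore extends to a global section after multiplication by a power of $y_u$. So $\cF$ is a quotient of a finite sum of sheaves $\cO\tw{-j}$. As a complex of vector spaces, the \v{C}ech complex of $\cO(a)$ is that of the corresponding line bundle on the ordinary toric variety. The assertions on cohomology follow by descending induction on $i$. Finally, $\operatorname{End}(\cF)$ embeds in a finite sum of spaces $H^0(\cF\tw{j})$.

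(ii) The groups $\operatorname{Tor}^S_i(k,-)$ are computed by a Koszul complex of length $N_P$. For each cone $\sigma$, some variable $y_u$ acts bijectively on $\bigoplus_{j\in\ZZ}\cF\tw{j}(\sigma)$, so the Koszul complex of this module is exact. In degree $j$ we obtain an exact sequence of sheaves of vector spaces whose terms are sums of copies of $\cF\tw{j-N_P},\dots,\cF\tw{j}$. If $j\ge j_0+N_P$ these have no higher cohomology, so the sequence of global sections is exact. Hence all the Tor groups of the module in question vanish in degrees $j\geq j_0+N_P$.
\end{proof}

\begin{lemma}\label{lemma: maximal}
Let $J\subset G$ be maximal among the subsets with $\cF_J\ne0$. Then $J=G(\sigma)$ for a cone $\sigma$, and $\cF_J(\sigma)=H^0(\cF_J)\neq0$. Moreover $\omega$ vanishes on $\sigma^\perp$, so that $|J|\ge n$.
\end{lemma}
\begin{proof}
Since $\cF_J\neq 0$, the set $J$ is the set of rays of some cone $\sigma$. Let $\tau\supset\sigma$ and $h\in G(\tau)\setminus J$. By maximality $t_h$ acts surjectively on $\cF_J(\tau)$, hence bijectively. So $\cF_J(\tau)=\cF_J(\sigma)$ for all $\tau\supset\sigma$. It follows that $\cF_J(\sigma)=H^0(\cF_J)$, and that this space has finite dimension $r>0$. The monomials $z^m$ with $m\in\sigma^\perp$ act invertibly on it. Taking determinants gives $q^{r\omega(m,m')}=1$ for $m,m'\in\sigma^\perp\cap\Lambda$, and so $\omega(m,m')=0$.
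\end{proof}

\section{Logarithmic lattices}\label{section: lattices}

\subsection{Logarithmic sheaves and their residues}

\begin{defn}
A coherent sheaf $\cF$ is logarithmic if $\cF_{\{g,h\}}=0$ for all $g,h\in G$ with $\omega(g,h)\ne0$.
\end{defn}

Twists and quotients of a logarithmic sheaf are logarithmic. So are subsheaves, by Lemma \ref{lemma: artin-rees}(ii). If $\cF$ is logarithmic and $\cF_J\neq0$, then $J$ is isotropic. Lemma \ref{lemma: maximal} therefore shows that \emph{a logarithmic sheaf that vanishes on all isotropic cones is zero}.

Let $\cF$ be logarithmic and let $g\in G(\sigma)$. Let $\sigma_0$ be the face of $\sigma$ spanned by the rays orthogonal to $g$. By Lemma \ref{lemma: artin-rees}(iii) we have $\cF_g(\sigma)=\cF_g(\sigma_0)$. The monomial $z^g$ is a unit of $A_{\sigma_0}$, and it is central modulo $t_g$. Hence multiplication by $z^g$ defines an automorphism $\rho_g$ of the coherent sheaf $\cF_g$. We call it the \emph{residue} along $g$. It is functorial in $\cF$.

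Since $\operatorname{End}(\cF_g)$ is finite dimensional, $\rho_g$ has a minimal polynomial $p_g$. We get a finite decomposition into nonzero generalized eigensheaves
\[ \cF_g=\bigoplus_\lambda\cF_g^\lambda . \]
The rational numbers $\nu(\lambda)$ are the \emph{exponents} of $\cF$ along $g$. The relation $z^gt_g=qt_gz^g$ shows that the eigenvalues for $\cF(a)$ are the $q^{-a_g}\lambda$. On an isotropic cone $\sigma$ containing $g$, we have $z^g\in A_\sigma^\times$ and
\begin{equation}\label{eqn: b-function}
p_g(z^g)\,\cF(\sigma)\subset t_g\,\cF(\sigma).
\end{equation}
On such a cone $z^g$ commutes with $z^h$ and $t_h$ for all $h\in G(\sigma)\setminus\{g\}$.

\subsection{A fan that depends only on the multiplicity}

A \emph{lattice} of a finitely generated $A$-module $M$ is a coherent sheaf $\cE$ such that $\cE(0)=M$ and all the maps $\cE(\sigma)\to M$ are injective. For example, a finite dimensional generating subspace $W$ defines the lattice $\sigma\mapsto A_\sigma W$.

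Let $\mathcal{L}_e$ be the finite set of rational Lagrangian subspaces $L\subset\Lambda_\RR$ such that the Pl\"ucker coordinates of a basis of $L\cap\Lambda$ have absolute value at most $e$. From now on, $\Sigma$ is a fan in which every $L\in\mathcal{L}_e$ is a union of cones. We can obtain one by refining the fan of a hyperplane arrangement. We choose $\Sigma$ and $P$ once and for all in terms of $n$ and $e$.

In this subsection $M$ is a holonomic module with $e(M)\le e$, generated by $W$. For $U\subset\Lambda_\RR$ we write $M_U=\sum_{m\in U\cap\Lambda}z^mW$. We first work on an auxiliary fan that depends on $M$.

\begin{lemma}\label{lemma: fine fan}
There is a fan $\Sigma'$ refining $\Sigma$ with the following property. Let $\cE'$ be the lattice on $\Sigma'$ defined by $W$. Every set of rays $J$ with $\cE'_J\ne0$ is contained in some $L\in\mathcal{L}_e$.
\end{lemma}
\begin{proof}
Let $S_0\subset S$ be generated by the $y_m$ with $|m|\le1$. Choose a basis of $W$. The graded $S_0$-module $\bigoplus_jB_jW$ is a quotient of the free module $S_0\otimes W$. We give the monomial $y_{m_1}\cdots y_{m_j}\otimes w$ the weight $m_1+\dots+m_j\in\Lambda$. Choose a universal Gr\"obner basis of the kernel. Let $\Sigma'$ be a refinement of $\Sigma$ such that, whenever the weights $m,m'$ occur in one element of this basis, the function $\omega(-,m'-m)$ does not change sign on any cone.

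Let $\sigma\in\Sigma'$. We claim that
\begin{equation}\label{eqn: intersection}
M_U\cap M_{U'}=M_{U\cap U'}\quad\text{whenever } U+\sigma^\vee\subset U\text{ and } U'+\sigma^\vee\subset U'.
\end{equation}
Pick $v$ in the relative interior of $\sigma$. Order the monomials first by degree, then by the value of $-\omega(v,-)$ on the weight, and then by any term order. If an element of the Gr\"obner basis has a leading monomial of weight $m$, then all of its weights lie in $m+\sigma^\vee$. So the division algorithm writes any monomial of weight $m$ as a combination of standard monomials with weights in $m+\sigma^\vee$. For $j\gg0$, the expansion of a given element of $M_U$ in the standard basis of $B_jW$ therefore involves only weights in $U$. The same holds for $U'$, and (\ref{eqn: intersection}) follows.

To prove the lemma we may assume that $J$ is maximal. Let $\sigma$ be the cone that it spans, and set
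\[ U=\{m:\omega(g,m)>0\text{ for some }g\in J\}. \]
By Lemma \ref{lemma: maximal}, $\cE'_J(\sigma)=M_{\sigma^\vee}/M_{\sigma^\vee\cap U}$ is not zero. By (\ref{eqn: intersection}) there is an element $f\in W$ that does not belong to $M_U$.

Consider the surjection $\pi:\Lambda\to\ZZ^J$ given by $\pi(m)=(\omega(g,m))_{g\in J}$. Elements $z^mf$ with distinct values of $\pi(m)$ are linearly independent. Indeed, in a nontrivial relation we could choose a term for which $\pi(m)$ is minimal in the product order and multiply by $z^{-m}$. This would give $f\in M_U$. Hence
\[ \#\{\pi(m):|m|\le j\}\le\dim B_jW. \]
Since $M$ is holonomic, this forces $|J|\le n$. Lemma \ref{lemma: maximal} now shows that $|J|=n$ and that $\sigma^\perp$ is Lagrangian. So $L=\sigma^\perp$ is the span of $J$.

Up to sign, the Pl\"ucker coordinates of $L$ are the maximal minors of $\pi$. Suppose that the minor for the standard basis vectors $m_1,\dots,m_n$ has absolute value $D\ne0$. Lift to $\Lambda$ a set of representatives for the $D$ cosets of $\sum\ZZ\pi(m_i)$, and add nonnegative integral combinations of the $m_i$. This produces $Dj^n/n!+O(j^{n-1})$ vectors of norm at most $j$ with distinct images. Therefore $D\le e$.
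\end{proof}

\begin{prop}\label{prop: logarithmic}
Every lattice $\cE$ of $M$ on the fan $\Sigma$ is logarithmic.
\end{prop}
\begin{proof}
Let $J$ be maximal with $\cE_J\ne0$, and let $\sigma\in\Sigma$ be the cone that it spans. Write $\fm=\fm_\sigma$. By Lemma \ref{lemma: maximal} we have $\cE(\sigma)\ne\fm\cE(\sigma)$. It suffices to show that $\sigma$ lies in some $L\in\mathcal{L}_e$. Suppose that it does not. By the choice of $\Sigma$, no such $L$ meets the relative interior of $\sigma$. We will show the following.
\begin{enumerate}[(a)]
\item $W\subset\fm A_\tau W$ for every cone $\tau\in\Sigma'$ contained in $\sigma$.
\item $\cE(\sigma)=\fm\cE(\sigma)$.
\end{enumerate}
Claim (b) is the desired contradiction.
\medskip

\noindent\textit{Proof of (a):} Suppose that the $A_\tau$-module $N=A_\tau W/\fm A_\tau W$ is not zero. Choose a maximal set $J'$ of rays of $\tau$ such that $N'=N/\sum_{g\in J'}t_gN$ is not zero. For the remaining rays $h$ of $\tau$, the elements $t_h$ act bijectively on $N'$. Since $N'$ is a quotient of $\cE'_{J'}(\tau)$, Lemma \ref{lemma: fine fan} shows that the cone spanned by $J'$ misses the relative interior of $\sigma$. So $J'$ lies in a proper face of $\sigma$, and there is a monomial $z^m\in\fm$ with $m$ orthogonal to $J'$. In $A_\tau$ this monomial is a product of a unit and of powers of the $t_h$. Thus it acts bijectively on $N'$. But it annihilates $N$, a contradiction.
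\medskip

\noindent\textit{Proof of (b):} Let $\tau$ run over the maximal cones of the subdivision of $\sigma$ induced by $\Sigma'$. Since $\Sigma'$ is projective, this subdivision is the normal fan of a polyhedron $Q=\operatorname{conv}\{u_\tau\}+\sigma^\vee$. Here $u_\tau\in\Lambda$, and $Q-u_\tau$ generates the cone $\tau^\vee$. By (a) there is an integer $c>0$ such that $W\subset\fm M_{c(Q-u_\tau)}$ for all $\tau$.

Let $j$ be $c$ times the number of cones $\tau$, and let $u$ be a lattice point of $jQ$. Then $u\in\sum\theta_\tau u_\tau+\sigma^\vee$ with $\theta_\tau\geq0$ and $\sum\theta_\tau=j$. For some $\tau$ we have $\theta_\tau\ge c$, and hence $u+c(Q-u_\tau)\subset jQ$. It follows that $z^uW\subset\fm M_{jQ}$. This proves that $M_{jQ}=\fm M_{jQ}$.

The $A_\sigma$-module $M_{jQ}$ is finitely generated, because $jQ$ lies in a translate of $\sigma^\vee$. It contains $z^m\cE(\sigma)$ when $m$ is far enough inside $\sigma^\vee$. Lemma \ref{lemma: artin-rees}(ii) gives $z^m\cE(\sigma)=\fm z^m\cE(\sigma)=z^m\fm\cE(\sigma)$, which proves (b).
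\end{proof}

\subsection{Normalized sheaves}

In order to argue by induction, we need to allow sheaves that are supported on boundary strata.

\begin{defn}
Let $I\subset G$ be isotropic. A nonzero logarithmic sheaf $\cF$ is normalized of type $I$ if it satisfies the following conditions.
\begin{enumerate}[(1)]
\item $\cF=\cF_I$, and for each $i\in I$ the residue $\rho_i$ has a single eigenvalue $\lambda_i$.
\item $\cF(-D_g)\to\cF$ is injective for all $g\notin I$.
\item The exponents along every ray lie in $[0,1)$.
\end{enumerate}
The dimension of $\cF$ is $s=n-|I|$.
\end{defn}

\begin{prop}\label{prop: normalized lattice}
Every nonzero holonomic module with $e(M)\le e$ has a lattice on $\Sigma$ that is normalized of type $\emptyset$.
\end{prop}
\begin{proof}
All lattices are logarithmic by Proposition \ref{prop: logarithmic}, so we only have to arrange (3). After twisting, we may start from a lattice $\cE$ whose exponents are all less than $1$. Fix a ray $g$. Write $\cE_g=\cE_g^-\oplus\cE_g^+$, where $\cE_g^-$ is the sum of the eigensheaves with negative exponents. Let $\widetilde\cE$ be the kernel of $\cE\to\cE_g^-$. It is a lattice, and there is an exact sequence
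\[ 0\longrightarrow\cE_g^-(-D_g)\longrightarrow\widetilde\cE_g\longrightarrow\cE_g^+\longrightarrow0 . \]
So the negative exponents along $g$ have increased by $1$, and the other exponents along $g$ are unchanged.

We claim that no new exponents appear along a ray $h\ne g$. Let $p_h$ be the minimal polynomial for $\cE_h$. We show that $p_h(\rho_h)$ vanishes on $\widetilde\cE_h$. Its image is logarithmic, so it is enough to check this on an isotropic cone $\sigma$ containing $h$. If $g\notin\sigma$, then $\widetilde\cE(\sigma)=\cE(\sigma)$. Otherwise $\widetilde\cE(\sigma)=t_g\cE(\sigma)+p(z^g)\cE(\sigma)$, where $p$ is the factor of $p_g$ that corresponds to $\cE_g^-$. The elements $z^h$ and $t_h$ commute with $z^g$, and they commute with $t_g$ exactly and up to a scalar, respectively. Hence (\ref{eqn: b-function}) for $\cE$ gives $p_h(z^h)\widetilde\cE(\sigma)\subset t_h\widetilde\cE(\sigma)$. This proves the claim.

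After finitely many of these modifications there are no negative exponents left.
\end{proof}

\begin{lemma}\label{lemma: transversal}
Let $\cF$ be normalized of type $I$. Let $J\subset G\setminus I$ and $g\in G\setminus(I\cup J)$. For all $a\in\ZZ^G$ the sequence
\begin{equation}\label{eqn: restriction}
0\longrightarrow\cF_J(a-D_g)\longrightarrow\cF_J(a)\longrightarrow\cF_{J\cup\{g\}}(a)\longrightarrow0
\end{equation}
is exact. In particular, each $\cF_g^\lambda$ is normalized of type $I\cup\{g\}$.
\end{lemma}
\begin{proof}
We may take $a=0$. We prove injectivity by induction on $|J|$, the case $J=\emptyset$ being condition (2). Choose $h\in J$. The kernel is logarithmic, so it suffices to work on an isotropic cone $\sigma$. We may assume that $\sigma$ contains $g$ and $J$. Set $N=\cF_{J\setminus\{h\}}(\sigma)$. By induction $t_g$ is injective on $N$. We must therefore show that
\[ K=(t_gN\cap t_hN)/t_gt_hN \]
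is zero. On the one hand, $K\subset t_hN/t_ht_gN$. So $K$ is annihilated by $p_g(z^g)$, and the roots of $p_g$ satisfy $\nu<1$.

On the other hand, $K$ is a submodule of $N'=t_gN/t_gt_hN$, and $t_gK=0$. By Lemma \ref{lemma: artin-rees}(i), $K$ embeds in $N'/t_g^jN'$ for some $j$. This module is a quotient of $t_gN/t_g^{j+1}N$, so it is annihilated by $\prod_{i=1}^jp_g(q^{-i}z^g)$. The roots of this polynomial satisfy $\nu\ge1$. The two polynomials are coprime, and hence $K=0$.

For the last assertion, condition (2) is the case $J=\{g\}$ of what we have proved. Condition (3) holds because $(\cF_g^\lambda)_h$ is a quotient of $\cF_h$.
\end{proof}

\section{The Fuchs relation}\label{section: fuchs}

Throughout this section $\cF$ is normalized of type $I$ and dimension $s$.

\subsection{Euler characteristics}

Set $\chi_\cF(a)=\chi(\cF(a))$. By (\ref{eqn: shift}), this function is invariant under translation by $\ell(\Lambda)$. Since $I$ is part of a basis of $\Lambda$, we have $\ZZ^G=\ell(\Lambda)+\ZZ^{G\setminus I}$. So $\chi_\cF$ is determined by its restriction to $\ZZ^{G\setminus I}$. For a function $\varphi$ we write $\Delta_g\varphi(a)=\varphi(a)-\varphi(a-D_g)$.

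Choose a lattice point $u$ in the relative interior of the face of $P$ that corresponds to $\sigma_I$, and set $d'=d-\ell(u)$. Then $d'_g=0$ for $g\in I$, and $d'_g>0$ otherwise. Multiplication by $y_u$ gives exact sequences of sheaves of vector spaces
\begin{equation}\label{eqn: hyperplane}
0\longrightarrow\cF(a)\tw{j-1}\longrightarrow\cF(a)\tw{j}\longrightarrow\cQ\tw{j}\longrightarrow0,\qquad\cQ=\cF(a)/\cF(a-d').
\end{equation}
The coherent sheaf $\cQ$ has a filtration whose quotients have the form $\cF_g(a')$ with $a-d'\le a'\le a$. Each $g\notin I$ occurs $d'_g$ times.

\begin{lemma}\label{lemma: degree}
The function $\chi_\cF$ is a polynomial of degree at most $s$. The coefficient of $j^s/s!$ in $\chi_\cF(a+jd)$ is a positive integer $\deg\cF$ that does not depend on $a$. If $s=0$, then every twist of $\cF$ has vanishing higher cohomology. If $s\ge1$, then
\[ \deg\cF=\sum_{g\notin I}\sum_\lambda d'_g\deg\cF_g^\lambda . \]
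\end{lemma}
\begin{proof}
Suppose that $s=0$. Then $\cF_g=0$ for $g\notin I$, because an isotropic set has at most $n$ elements. By (\ref{eqn: shift}) and (\ref{eqn: restriction}), all twists of $\cF$ have isomorphic cohomology. The assertions follow from Lemmas \ref{lemma: serre}(i) and \ref{lemma: maximal}.

Suppose that $s\ge1$. We have $\Delta_g\chi_\cF=\sum_\lambda\chi_{\cF_g^\lambda}$ for $g\notin I$. By induction, $\chi_\cF$ is a polynomial of degree at most $s$. The formula for $\deg\cF$ follows from (\ref{eqn: hyperplane}). The sum is not empty, by Lemma \ref{lemma: maximal}.
\end{proof}

For each isotropic set $I$ we fix a splitting $I^\perp\cap\Lambda=\ZZ I\oplus\Lambda_I$. The form $\omega$ is unimodular on $\Lambda_I$, which has rank $2s$. If $g\notin I$ and $\cF_g\ne0$, then $g\in I^\perp$. We write
\[ g=\bar g+\sum_{i\in I}n_{g,i}\,i\quad\text{with }\bar g\in\Lambda_I,\qquad \alpha_{g,\lambda}=\nu(\lambda)-\sum_{i\in I}n_{g,i}\,\nu(\lambda_i). \]
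By condition (3), the numbers $\alpha_{g,\lambda}$ are bounded in terms of $\Sigma$. Let $\partial_g=\partial/\partial a_g$. The Todd operator
\[ \operatorname{Td}_g=\frac{\partial_g}{1-\exp(-\partial_g)}=1+\tfrac12\partial_g+\cdots \]
acts on polynomials and satisfies $\operatorname{Td}_g\Delta_g=\partial_g$.

\begin{prop}\label{prop: fuchs}
We have the following equality of polynomials in $a\in\ZZ^{G\setminus I}$:
\[ s\cdot\chi_\cF(a)=\sum_{g\notin I}\sum_\lambda\operatorname{Td}_g\Big((a_g-\alpha_{g,\lambda})\,\chi_{\cF_g^\lambda}(a)\Big). \]
\end{prop}

\begin{example}
Let $n=1$ and $M=A/A(1+x+T)$. Take the normal fan of the Newton triangle, and the lattice $\cE$ generated by the class of $1$. It is a quotient of $\cO$ by a sheaf isomorphic to the analogue of $\cO_{\mathbb{P}^2}(-1)$, so $\chi(\cE)=1$. The three sheaves $\cE_g$ have length one, with residues $-1$, $-1$ and $-q^{1/2}$. At $a=0$ the proposition reads
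\[ \chi(\cE)=\sum_g\left(\tfrac12-\nu(\lambda_g)\right)=\tfrac32-\tfrac12 . \]
\end{example}

\subsection{Volumes on determinant lines}

For a coherent sheaf $\cG$, let $\det\cG$ denote the line $\bigotimes_i(\det H^i(\cG))^{(-1)^i}$. We use the following properties from \cite{knudsen-mumford}, applied to \v{C}ech complexes. A short exact sequence $0\to\cG'\to\cG\to\cG''\to0$ induces an isomorphism $\det\cG\cong\det\cG'\otimes\det\cG''$. It is functorial for $k$-linear isomorphisms of short exact sequences. For a $3\times3$ diagram with exact rows and columns, the isomorphisms obtained from the rows and from the columns agree up to sign.

A \emph{volume} on $\cG$ is a function $\mu:\det\cG\setminus\{0\}\to\QQ$ such that $\mu(cv)=\mu(v)+\nu(c)$ for $c\in k^\times$. Volumes form a torsor under $\QQ$, and a volume on the zero sheaf is just a number. Volumes on $\cG$ and $\cG'$ induce a difference volume on $\cG''$. Signs play no role, because $\nu(-1)=0$. The \emph{distortion} of a $k$-linear isomorphism $\phi$ between sheaves with volumes $\mu$ and $\mu'$ is the number $\mu'(\phi v)-\mu(v)$. If $\phi$ is an automorphism of $\cG$ with a single eigenvalue $\lambda$ and $\mu=\mu'$, then the distortion is $\nu(\lambda)\chi(\cG)$.

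Suppose that we are given a volume $\mu_\emptyset(a)$ on $\cF(a)$ for each $a\in\ZZ^{G\setminus I}$. Using (\ref{eqn: restriction}), we define volumes $\mu_J(a)$ on $\cF_J(a)$ for $J\subset G\setminus I$ by the rule
\[ \mu_{J\cup\{g\}}(a)=\mu_J(a)-\mu_J(a-D_g). \]
By the compatibility with $3\times3$ diagrams, $\mu_J$ does not depend on the order in which the elements of $J$ are added.

Let $R$ be the group algebra of $\ZZ^{G\setminus I}$ over $\QQ$. It is a localization of the polynomial ring in the $\Delta_g$. The $R$-module $\mathrm{Fun}=\operatorname{Hom}_\QQ(R,\QQ)$ of all functions $\ZZ^{G\setminus I}\to\QQ$ is injective. The submodule $\mathrm{Pol}$ of polynomials consists of the functions that are killed by a power of the augmentation ideal. It is also injective \cite[III.3.2]{hartshorne}, so there is an $R$-linear projection $\mathrm{Fun}\to\mathrm{Pol}$.

\begin{lemma}\label{lemma: volumes}
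The volumes $\mu_\emptyset(a)$ can be chosen so that $\mu_J=0$ whenever $\cF_J=0$.
\end{lemma}
\begin{proof}
Start with any choice, and write $\Delta_J=\prod_{g\in J}\Delta_g$. If $\cF_J=0$, then $\mu_J$ is an element of $\mathrm{Fun}$, and $\mu_{J'}=\Delta_{J'\setminus J}\mu_J$ for $J'\supset J$. Let $\mathfrak{b}\subset R$ be the ideal generated by the $\Delta_J$ with $\cF_J=0$. The relations among these monomials are generated by the pairwise ones, $\Delta_{J'\setminus J}\cdot\Delta_J=\Delta_{J\setminus J'}\cdot\Delta_{J'}$. Therefore $\Delta_J\mapsto\mu_J$ defines an $R$-linear map $\mathfrak{b}\to\mathrm{Fun}$. It extends to $R$ by injectivity. So there is a function $\varphi$ with $\Delta_J\varphi=\mu_J$ whenever $\cF_J=0$. We replace $\mu_\emptyset$ by $\mu_\emptyset-\varphi$.
\end{proof}

\subsection{Proof of the Fuchs relation}

\begin{proof}[Proof of Proposition \ref{prop: fuchs}]
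Choose volumes as in Lemma \ref{lemma: volumes}, and write $\chi=\chi_\cF$. For $h\in\Lambda_I$ we have $\ell(h)\in\ZZ^{G\setminus I}$. Let $c_h(a)$ be the distortion of $z^h:\cF(a)\to\cF(a+\ell(h))$. We claim that the following identities hold.
\begin{enumerate}[(a)]
\item $c_{h'}(a)+c_h(a+\ell(h'))=c_{h+h'}(a)+\frac12\omega(h,h')\chi(a)$.
\item If $\cF_g=0$, then $\Delta_gc_h=0$ for all $h$.
\item If $g\notin I$ and $\cF_g\ne0$, then $\Delta_gc_{\bar g}(a)=\sum_\lambda(\alpha_{g,\lambda}-a_g)\chi_{\cF_g^\lambda}(a)$.
\end{enumerate}
Part (a) follows from $z^hz^{h'}=q^{\omega(h,h')/2}z^{h+h'}$. By functoriality, $\Delta_gc_h(a)$ is the distortion of $z^h:\cF_g(a)\to\cF_g(a+\ell(h))$ for the volumes $\mu_{\{g\}}$. This gives (b).

For (c), note that $\ell(\bar g)$ is supported on rays $g'$ that are not orthogonal to $I\cup\{g\}$. For such a ray we have $\cF_{\{g,g'\}}=0$, and hence $\mu_{\{g,g'\}}=0$. So the natural maps $\cF_g(a-D_{g'})\to\cF_g(a)$ are isomorphisms of distortion zero. They identify $\cF_g(a+\ell(\bar g))$ with $\cF_g(a)$. Under this identification, $z^{\bar g}$ becomes the automorphism $\rho_g\prod_{i\in I}\rho_i^{-n_{g,i}}$ of $\cF_g(a)$. Its only eigenvalue on $\cF_g^\lambda(a)$ is $q^{-a_g}\lambda\prod\lambda_i^{-n_{g,i}}$. This proves (c).

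The identities (a), (b) and (c) are $R$-linear in the functions $c_h$, and their other terms are polynomials. After applying the projection $\mathrm{Fun}\to\mathrm{Pol}$, we may therefore assume that all the $c_h$ are polynomials. By (a), their degrees are bounded independently of $h$.

We now pass to the Lie algebra. Let $\mathrm{Pol}'$ be the space of polynomials of degree at most some bound for the degrees of $\chi$ and the $c_h$. Adjoin a basis vector $\mathbf{v}$, and define operators on $\mathrm{Pol}'\oplus\QQ\mathbf{v}$ by
\[ U_h\varphi=\varphi(\,\cdot+\ell(h)),\qquad U_h\mathbf{v}=\mathbf{v}+c_h,\qquad Z\varphi=0,\qquad Z\mathbf{v}=\chi \qquad(\varphi\in\mathrm{Pol}'). \]
The $U_h$ are unipotent. They commute with $Z$, because $\chi$ is invariant under $\ell(\Lambda)$. Identity (a) says that
\[ U_{h'}U_h=U_{h+h'}\exp\left(\tfrac12\omega(h,h')Z\right). \]
It follows that the logarithms $X_h=\log U_h$ satisfy $[X_{h'},X_h]=\omega(h,h')Z$. By the Campbell--Hausdorff formula, $X_h$ is additive in $h$. On $\mathrm{Pol}'$ it acts as the derivation $\xi_h=\sum_{g\notin I}\omega(h,g)\partial_g$. The polynomials $\eta_h=X_h\mathbf{v}$ are thus additive in $h$, and they satisfy
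\begin{equation}\label{eqn: lie}
\xi_{h'}\eta_h-\xi_h\eta_{h'}=\omega(h,h')\chi,\qquad c_h=\frac{\exp(\xi_h)-1}{\xi_h}\,\eta_h .
\end{equation}
The operator in the second equation is a power series in $\xi_h$ with constant term $1$. So (b) gives $\partial_g\eta_h=0$ when $\cF_g=0$. The right-hand side of (c) is invariant under translation by $\ell(\bar g)$, hence is killed by $\xi_{\bar g}$. So (c) gives $\Delta_g\eta_{\bar g}=\Delta_gc_{\bar g}$.

Let $h_1,\dots,h_s,h'_1,\dots,h'_s$ be a symplectic basis of $\Lambda_I$, with $\omega(h_l,h'_l)=1$. For $g\in I^\perp$ we have $\sum_l\big(\omega(h'_l,g)h_l-\omega(h_l,g)h'_l\big)=-\bar g$. Summing the first equation of (\ref{eqn: lie}) over the pairs $(h_l,h'_l)$, we obtain
\[ s\chi=\sum_l\big(\xi_{h'_l}\eta_{h_l}-\xi_{h_l}\eta_{h'_l}\big)=-\sum_{g}\partial_g\eta_{\bar g}=-\sum_{g}\operatorname{Td}_g\Delta_gc_{\bar g}, \]
where $g$ runs over the rays outside $I$ with $\cF_g\ne0$. We conclude by (c).
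\end{proof}

\section{Boundedness}\label{section: boundedness}

\subsection{Uniform vanishing for normalized sheaves}

Fix an integer $b$. In this subsection a quantity is called \emph{bounded} if it has a bound that depends only on $\Sigma$, $P$, $b$ and the twist $a\in\ZZ^G$ under consideration.

\begin{lemma}\label{lemma: polynomial bounded}
If $\cF$ is normalized and $\deg\cF\le b$, then the coefficients of $\chi_\cF$ are bounded.
\end{lemma}
\begin{proof}
If $s=0$, then $\chi_\cF$ is the constant $\deg\cF$. If $s\ge1$, Lemma \ref{lemma: degree} shows that there are at most $b$ sheaves $\cF_g^\lambda$ with $g\notin I$, and that each has degree at most $b$. The numbers $\alpha_{g,\lambda}$ are bounded. The lemma follows from Proposition \ref{prop: fuchs} by induction on $s$.
\end{proof}

\begin{lemma}\label{lemma: no sections}
Let $\cF$ be normalized of dimension $s\ge1$, with $\deg\cF\le b$. The integers $j_0$ such that $H^0(\cF(a)\tw{j_0})\ne0$ are bounded below, with a bound of the above kind.
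\end{lemma}
\begin{proof}
Let $f$ be a nonzero section, and let $\cG_0\subset\cF(a)\tw{j_0}$ be the subsheaf that it generates. We saturate $\cG_0$ along the rays outside $I$. That is, we let $\cG\subset\cF$ be the largest subsheaf such that
\[ \cG\Big(a+j_0d-c\sum_{g\notin I}D_g\Big)\subset\cG_0\quad\text{for some }c . \]
Then $\cG_0\subset\cG(a)\tw{j_0}$. For $g\notin I$, the elements $t_g$ act injectively on $\cF/\cG$, so that $\cG_g$ is a subsheaf of $\cF_g$. Hence $\cG$ is normalized of type $I$. Its degree $\varepsilon$ satisfies $1\le\varepsilon\le b$, by comparison of sections in large twists. By Lemma \ref{lemma: polynomial bounded},
\[ \chi_\cG(a+jd)=\varepsilon j^s/s!+\beta j^{s-1}+\cdots\quad\text{with }\beta\text{ bounded}. \]

The sheaf $\cG_0$ lies between two twists of $\cG$, so $h^0(\cG_0\tw{j})=\varepsilon j^s/s!+O(j^{s-1})$. The map $S_j\to H^0(\cO\tw{j})$ is surjective. By Lemma \ref{lemma: serre}(i) we therefore have $H^0(\cG_0\tw{j})=S_jf$ for $j\gg0$. Passing to the initial ideal of the annihilator of $f$, we see that $\dim S_jf$ is the Hilbert function of a standard graded commutative algebra. By the theorem of Macaulay and Gotzmann \cite[Thm.~4.3.2]{bruns-herzog}, its Hilbert polynomial is a finite sum
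\[ \sum_{i\geq1}\binom{j+s_i-i+1}{s_i},\qquad s_1\ge s_2\ge\dots\ge0 . \]
Comparing leading terms gives $s_1=\dots=s_\varepsilon=s$. For $j\gg0$ it follows that
\[ \chi_\cG(a+(j_0+j)d)\ \ge\ \dim S_jf\ \ge\ \varepsilon(j-\varepsilon)^s/s! . \]
The coefficients of $j^s$ on the two sides agree. Comparing those of $j^{s-1}$, we find that $j_0\ge-\varepsilon-(s-1)!\,|\beta|$.
\end{proof}

\begin{prop}\label{prop: vanishing}
There is a bounded integer $j_0$ such that $H^i(\cF(a)\tw{j})=0$ for all $i>0$, all $j\ge j_0$ and all normalized sheaves $\cF$ with $\deg\cF\le b$.
\end{prop}
\begin{proof}
We use induction on the dimension $s$. The case $s=0$ is part of Lemma \ref{lemma: degree}. Suppose that $s\ge1$, write $\cF'=\cF(a)$, and consider the sequences (\ref{eqn: hyperplane}).

The sheaf $\cQ$ is an iterated extension of a bounded number of sheaves $\cF_g^\lambda(a')$, with $a'$ in a fixed finite set. By induction there is a bounded integer $j_1\geq 0$ such that these sheaves, and hence $\cQ$, have no higher cohomology in twists $j\ge j_1$. For $i\ge2$ and $j\ge j_1$ we get $H^i(\cF'\tw{j-1})\cong H^i(\cF'\tw{j})$. These groups vanish by Lemma \ref{lemma: serre}(i). It remains to deal with $H^1$.

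We first bound $h^1(\cF'\tw{j_1})$. The numbers $h^0(\cF_g^\lambda(a')\tw{j})$ do not decrease with $j$, by (\ref{eqn: hyperplane}) for $\cF_g^\lambda$. At $j=j_1$ they are Euler characteristics, so they are bounded by Lemma \ref{lemma: polynomial bounded}. Hence $h^0(\cQ\tw{j})$ is bounded uniformly for $j\le j_1$. Lemma \ref{lemma: no sections} and (\ref{eqn: hyperplane}) now show that $h^0(\cF'\tw{j_1})$ is bounded. Therefore so is
\[ h^1(\cF'\tw{j_1})=h^0(\cF'\tw{j_1})-\chi(\cF'\tw{j_1}). \]

For $j\ge j_1$ we have $h^1(\cF'\tw{j})\le h^1(\cF'\tw{j-1})$. Equality holds exactly when $H^0(\cF'\tw{j})\to H^0(\cQ\tw{j})$ is surjective. Suppose that this happens for some $j\ge j_1+N_P$. The restriction maps are $S$-linear, so Lemma \ref{lemma: serre}(ii) for $\cQ$ shows that they are surjective in all larger degrees. Then $h^1$ is constant from that point on, and hence it is zero. Thus $h^1(\cF'\tw{j})$ decreases strictly for $j\ge j_1+N_P$ until it vanishes. We can take $j_0=j_1+N_P+h^1(\cF'\tw{j_1})$.
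\end{proof}

\subsection{Holonomic modules}

We let $S$ act on $A$-modules through the surjection $S\to A$ given by $y_m\mapsto z^m$.

\begin{prop}\label{prop: filtration}
Let $M$ be holonomic with $e(M)\le e$. There is an exhaustive filtration $F_0\subset F_1\subset\cdots$ of $M$, with $z^mF_j\subset F_{j+1}$ for $m\in P\cap\Lambda$, that has the following properties.
\begin{enumerate}[(i)]
\item The $S$-module $\bigoplus_jF_j$ is generated in degree $0$, with relations in degrees less than $N_P$.
\item The function $j\mapsto\dim F_j$ belongs to a finite set that depends only on $n$ and $e$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $M\neq0$. Let $\cE$ be the normalized lattice given by Proposition \ref{prop: normalized lattice}. The spaces $H^0(\cE\tw{j})$ form an increasing filtration of $M$. It is exhaustive, because all the $d_g$ are positive.

Choose $c$ such that $|m|\le c$ on $P$. By Lemma \ref{lemma: serre}, the $S$-module $\bigoplus_{j\geq0}H^0(\cE\tw{j})$ is finitely generated. So $H^0(\cE\tw{j})\subset B_{cj}W$ for some finite dimensional $W\subset M$ and all $j\geq0$. It follows that $\deg\cE\le c^ne$.

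Let $j_0$ be as in Proposition \ref{prop: vanishing}, for $a=0$ and $b=c^ne$. It depends only on $n$ and $e$. Set $F_j=H^0(\cE\tw{j_0+N_P+j})$. Part (i) follows from Lemma \ref{lemma: serre}(ii), applied with $j_0$ and with $j_0+N_P$. The function $\dim F_j=\chi_\cE((j_0+N_P+j)d)$ is an integer-valued polynomial of degree $n$ whose coefficients are bounded by Lemma \ref{lemma: polynomial bounded}. This proves (ii).
\end{proof}

\begin{thm}\label{thm: main}
There is a constant $C=C(n,e)$, independent of $k$ and $q$, such that every holonomic $A$-module $M$ with $e(M)\le e$ is the cokernel of a matrix with at most $C$ rows and columns and with entries in $B_C$.
\end{thm}
\begin{proof}
Let $\Gamma=\bigoplus F_j$ be as in Proposition \ref{prop: filtration}. The central variable $y_0$ acts by the inclusions $F_j\subset F_{j+1}$, so $\Gamma/(y_0-1)\Gamma=M$. The action of $S$ on $M$ factors through $A$, and hence $A\otimes_S\Gamma=M$. A presentation of $\Gamma$ therefore gives a presentation of $M$ with $\dim F_0$ generators and with relations supported in $N_PP$. These relations lie in a vector space of bounded dimension, so a bounded number of them suffices. None of the bounds involves $k$, $q$ or $\nu$.
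\end{proof}

\begin{coroll}\label{coroll: family}
There are an affine $k$-scheme $Y$ of finite type and a finitely generated $A\otimes\cO(Y)$-module $\mathcal{M}$, flat over $Y$, whose fibers at closed points are exactly the holonomic modules of multiplicity at most $e$, up to isomorphism.
\end{coroll}
\begin{proof}
Start with the disjoint union of the affine spaces of matrices in Theorem \ref{thm: main}, and with the universal cokernel. Restrict it to an integral affine subscheme, and filter the result by applying the $B_j$ to the generators. The associated graded module is finitely generated over a skew polynomial ring. After inverting the leading coefficients of a Gr\"obner basis at the generic point, all of its graded pieces are free. Over the resulting open set the family is flat, and the function $j\mapsto\dim B_jW$ is the same for all fibers. By Noetherian induction we obtain a finite stratification by such affine subschemes. Let $Y$ be the disjoint union of the strata on which the multiplicity is at most $e$.
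\end{proof}

\subsection{Rational \texorpdfstring{$q$}{q}-difference systems}

Let $\KK=k(x_1,\dots,x_n)$, and let $T_i$ act on $\KK$ by $x_i\mapsto qx_i$. A \emph{rational system} of rank $r\geq1$ is an $r$-dimensional $\KK$-vector space $V$ with commuting semilinear bijections $T_1,\dots,T_n$. Choose a basis $\mathbf{f}=(f_1,\dots,f_r)$. For $\gamma\in\ZZ^n$, define $\Phi_\gamma\in\mathrm{GL}_r(\KK)$ by $T^\gamma\mathbf{f}=\mathbf{f}\,\Phi_\gamma$. Then $\Phi_{\gamma+\gamma'}=\Phi_\gamma\,T^\gamma(\Phi_{\gamma'})$.

The degree of a matrix over $\KK$ is the degree of its polar divisor on $\mathbb{P}^n$. Equivalently, it is the least $D$ such that the entries can be written as quotients of polynomials of degree at most $D$ with a common denominator. It is subadditive under products and invariant under the $T_i$. Let $\be_1,\dots,\be_n$ be the standard basis of $\ZZ^n$. The \emph{degree growth}
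\[ \delta(V)=\max_{\gamma=\pm\be_i}\ \lim_{j\to\infty}\frac{\deg\Phi_{j\gamma}}{j} \]
exists and does not depend on the basis. It is a lower bound for $\max_i\deg\Phi_{\pm\be_i}$ in every basis.

Sabbah \cite{sabbah} showed that rational systems give rise to holonomic modules. We need a quantitative version.

\begin{lemma}\label{lemma: submodule}
If $\delta(V)\le\delta$, then $V$ is spanned over $\KK$ by a holonomic $A$-submodule $M$ with $e(M)\le r\big(4n\delta+(n+1)(\delta+1)\big)^n$.
\end{lemma}
\begin{proof}
Let $Z$ be a prime divisor of $\mathbb{G}_m^n$, with local ring $\cO_Z$. Let $E_Z^\gamma$ be the $\cO_Z$-span of $T^\gamma\mathbf{f}$. Let $Z_\gamma$ be the translate of $Z$ such that $T^\gamma\cO_{Z_\gamma}=\cO_Z$. Then $T^\gamma E_{Z_\gamma}^{\gamma'}=E_Z^{\gamma+\gamma'}$. There is a finite set $\mathcal{S}$ of divisors such that $E_Z^{\gamma+\be_i}=E_Z^\gamma$ for all $i$ unless $Z_\gamma\in\mathcal{S}$. The exceptional $\gamma$ form finitely many cosets of the stabilizer of $Z$.

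The stabilizer consists of the $\gamma$ that are orthogonal to all differences of exponents in an equation of $Z$. There are two cases.
\begin{enumerate}[(1)]
\item The stabilizer has corank at least $2$. The complement of a tube around its span is connected. So $E_Z^\gamma$ takes a single value $E_Z$ outside finitely many cosets.
\item $Z=\{x^\alpha=c\}$ for a primitive vector $\alpha$, and $Z_\gamma=\{x^\alpha=cq^{\alpha\cdot\gamma}\}$. Then $E_Z^\gamma$ takes a single value $E_Z^\pm$ for $\pm\alpha\cdot\gamma\gg0$. We set $E_Z=E_Z^++E_Z^-$. Let $\kappa_Z$ be the least $\kappa\geq0$ such that multiplication by $(x^\alpha-c)^\kappa$ maps each of $E_Z^\pm$ into the other.
\end{enumerate}
In both cases $T^\gamma E_{Z_\gamma}=E_Z$, so that $\bigcap_ZE_Z$ is an $A$-module. For an orbit that misses $\mathcal{S}$ we have $E_Z=E_Z^\gamma$ for all $\gamma$. In each of the other orbits, $E_Z^0\subset E_Z$ for all but finitely many $Z$. Hence there is a nonzero polynomial $p$ such that $W=\sum_lk\,pf_l$ lies in $\bigcap_ZE_Z$. Set $M=AW$.

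We estimate the poles of the coordinates of the elements of $B_jW$. The divisors of type (1) contribute $O(1)$ in total, because $E_Z=E_Z^0$ for almost all of them. In an orbit of type (2) that meets $\mathcal{S}$, poles occur along at most $2|\alpha|_\infty j+O(1)$ divisors. Their orders are bounded, and they are at most $\kappa_Z$ with $O(1)$ exceptions. So the divisors of the torus contribute at most $2\theta j+O(1)$, where
\[ \theta=\sum_{\text{orbits of type (2)}}|\alpha|_\infty\,\kappa_Z\deg Z . \]
Consider one such orbit, and choose $i$ with $|\alpha_i|=|\alpha|_\infty$. Along $|\alpha|_\infty j-O(1)$ of its divisors, $\Phi_{j\be_i}$ is a transition matrix between $E^+$ and $E^-$. There either it or its inverse has a pole of order $\kappa_Z$. Since $\deg\Phi_\gamma^{-1}=\deg\Phi_{-\gamma}$, summing over $i$ gives $\theta\le2n\delta$.

The $n+1$ coordinate hyperplanes of $\mathbb{P}^n$ are invariant. Along each of them, subadditivity bounds the order of the poles by $(\delta+1)j+O(1)$. Altogether, the coordinates of the elements of $B_jW$ have poles bounded by a single divisor of degree at most $\big(4n\delta+(n+1)(\delta+1)\big)j+O(1)$. The lemma follows by counting the sections of this divisor.
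\end{proof}

\begin{thm}\label{thm: rational}
There is a constant $C=C(n,r,\delta)$ such that every rational system of rank $r$ with $\delta(V)\le\delta$ has a basis in which $\deg\Phi_{\be_i}\le C$ for all $i$.
\end{thm}
\begin{proof}
Let $M\subset V$ be as in Lemma \ref{lemma: submodule}, with the filtration $F_j$ of Proposition \ref{prop: filtration}. If $\KK F_{j+1}=\KK F_j$, then this subspace is stable under all the $T_i^{\pm1}$, so it equals $V$. Hence $F_r$ contains a basis $f_1,\dots,f_r$ of $V$. Extend it to a $k$-basis of $F_{r+1}$. This space has bounded dimension and contains all the $T_if_l$. By Cramer's rule, it suffices to show that the $\KK$-linear relations among the basis vectors of $F_{r+1}$ are spanned by relations with polynomial coefficients of bounded degree.

Let $K$ be the kernel of the surjection $S\otimes F_{r+1}\to\bigoplus_{j\ge r+1}F_j$. Let $S'\subset S$ be the commutative polynomial ring generated by $y_0$ and the variables that map to $x_1,\dots,x_n$. The polynomial relations are obtained from $K\cap(S'\otimes F_{r+1})$ by setting $y_0=1$. Order the monomials first by degree, then by their degree in the variables outside $S'$, and then by a fixed term order. The elements of a Gr\"obner basis of $K$ that lie in $S'\otimes F_{r+1}$ generate this intersection.

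By Proposition \ref{prop: filtration}(ii), the Hilbert function of $K$ belongs to a finite set that depends only on $n$, $r$ and $\delta$. Distinct monomial submodules with the same Hilbert function are incomparable. Maclagan \cite{maclagan} proved that every antichain of monomial ideals is finite, and the same then holds for tuples of monomial ideals. So there are finitely many possibilities for the initial submodule of $K$. It follows that $K$ has a Gr\"obner basis of bounded degree, as required.
\end{proof}

{\footnotesize
\begin{thebibliography}{ADK89}

\bibitem[ADK89]{adk} E.~Arbarello, C.~De Concini and V.~Kac. The infinite wedge representation and the reciprocity law for algebraic curves. In \emph{Theta functions, Bowdoin 1987}, Proc. Sympos. Pure Math. 49, Part 1, 1989.

\bibitem[AZ94]{artin-zhang} M.~Artin and J.~J. Zhang. Noncommutative projective schemes. \emph{Adv. Math.} 109 (1994), 228--287.

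\bibitem[BG00]{brookes-groves} C.~J.~B. Brookes and J.~R.~J. Groves. Modules over crossed products of a division ring by a free abelian group. I. \emph{J. Algebra} 229 (2000), 25--54.

\bibitem[BH98]{bruns-herzog} W.~Bruns and J.~Herzog. \emph{Cohen--Macaulay rings}. Revised edition, Cambridge University Press, 1998.

\bibitem[BS80]{bieri-strebel} R.~Bieri and R.~Strebel. Valuations and finitely presented metabelian groups. \emph{Proc. London Math. Soc.} (3) 41 (1980), 439--464.

\bibitem[CLS13]{cls} L.~Cirio, G.~Landi and R.~Szabo. Algebraic deformations of toric varieties I. General constructions. \emph{Adv. Math.} 246 (2013), 33--88.

\bibitem[Del70]{deligne} P.~Deligne. \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}. Lecture Notes in Math. 163, Springer, 1970.

\bibitem[EV86]{esnault-viehweg} H.~Esnault and E.~Viehweg. Logarithmic de Rham complexes and vanishing theorems. \emph{Invent. Math.} 86 (1986), 161--194.

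\bibitem[FH20]{fernandez-herrero} A.~Fernandez Herrero. On the quasicompactness of the moduli stack of logarithmic $G$-connections over a curve. arXiv preprint, 2020.

\bibitem[Har77]{hartshorne} R.~Hartshorne. \emph{Algebraic geometry}. Springer, 1977.

\bibitem[HT22]{hu-teyssier} H.~Hu and J.-B. Teyssier. Cohomological boundedness for flat bundles on surfaces and applications. arXiv:2204.14230.

\bibitem[KM76]{knudsen-mumford} F.~Knudsen and D.~Mumford. The projectivity of the moduli space of stable curves. I. \emph{Math. Scand.} 39 (1976), 19--55.

\bibitem[Kon10]{kontsevich} M.~Kontsevich. Holonomic $\mathcal{D}$-modules and positive characteristic. arXiv:1010.2908.

\bibitem[KP92]{khovanskii-pukhlikov} A.~Khovanskii and A.~Pukhlikov. The Riemann--Roch theorem for integrals and sums of quasipolynomials on virtual polytopes. \emph{Algebra i Analiz} 4 (1992), 188--216.

\bibitem[Mac01]{maclagan} D.~Maclagan. Antichains of monomial ideals are finite. \emph{Proc. Amer. Math. Soc.} 129 (2001), 1609--1615.

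\bibitem[Moc26]{mochizuki} T.~Mochizuki. Algebraic integrable connections with bounded irregularity. arXiv:2603.02750.

\bibitem[Mum66]{mumford} D.~Mumford. \emph{Lectures on curves on an algebraic surface}. Princeton University Press, 1966.

\bibitem[Rai25]{rains} E.~Rains. The (noncommutative) geometry of difference equations. arXiv:2504.16187.

\bibitem[Sab93]{sabbah} C.~Sabbah. Syst\`emes holonomes d'\'equations aux $q$-diff\'erences. In \emph{$D$-modules and microlocal geometry (Lisbon, 1990)}, de Gruyter, 1993, 125--147.

\bibitem[Sim94]{simpson} C.~Simpson. Moduli of representations of the fundamental group of a smooth projective variety. I. \emph{Publ. Math. IH\'ES} 79 (1994), 47--129.

\bibitem[Stu96]{sturmfels} B.~Sturmfels. \emph{Gr\"obner bases and convex polytopes}. American Mathematical Society, 1996.

\bibitem[Tev07]{tevelev} J.~Tevelev. Compactifications of subvarieties of tori. \emph{Amer. J. Math.} 129 (2007), 1087--1104.

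\end{thebibliography}}

\end{document}
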